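# The Conway–Sloane bound for quantizers in dimensions three to eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the mean squared distance to a set of points of given density in $\mathbb R^n$. In 1985 Conway and Sloane conjectured that it is at least the value which a tiling of space by regular simplices would give. We prove this for $3\le n\le 8$, with no lattice assumption. As a consequence, the lattice $E_8$ is within $0.07\%$ of the optimum among all quantizers, and the body-centred cubic lattice is within $0.86\%$.

**Contents.** 1. Introduction. 2. Preliminaries and the regular simplex. 3. Proof of Theorem 1.1: inequalities on Delaunay simplices. 4. Further remarks and applications. Appendix.

## 1. Introduction

Let $X\subset\mathbb R^n$ be a periodic set, that is, a finite union of translates of a lattice, with $\rho(X)$ points per unit volume. We write $d(y,X)$ for the distance from $y$ to $X$, and $\langle f\rangle_A$ for the mean of $f$ over $A$. The subscript is omitted for the mean over a period. The *normalized second moment* of $X$ is
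$$G(X)=\frac1n\,\rho(X)^{2/n}\,\langle d(\cdot,X)^2\rangle .$$

The infimum $G_n$ of $G(X)$ governs the asymptotic error of optimal vector quantization [16, 11]. It is known only for $n\le2$; in the plane, Fejes Tóth [9] proved that the honeycomb is optimal. For $n=3$ the expected minimizer is the body-centred cubic lattice, see Gersho [10] and, for a recent account, Aydin and Iacobelli [2]. Its optimality *among lattices* is due to Barnes and Sloane [3]. Liu [13] has recently solved the lattice problem for $n=4$, and has given a lower bound for lattices in every dimension by counting Voronoi facets.

For arbitrary sets and $3\le n\le8$, the best explicit lower bound that we know of is Zador's sphere bound
$$G_n\ge \frac{\omega_n^{-2/n}}{n+2},$$
where $\omega_n$ is the volume of the unit ball.

A better bound was proposed by Conway and Sloane [5], see also [6, Chapter 2]. Let $T$ be a regular $n$-simplex with vertex set $\mathrm{vert}\,T$. Let $\rho_T$ be the sum of its solid angles, measured as fractions of the full angle, divided by $|T|$. If copies of $T$ tiled space, their vertices would have density $\rho_T$ and normalized second moment
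$$\Gamma_n=\frac1n\,\rho_T^{2/n}\,\langle d(\cdot,\mathrm{vert}\,T)^2\rangle_T .$$
The conjecture states that $G_n\ge\Gamma_n$. It is the analogue of the simplex bounds of Rogers [15] for packings and of Coxeter, Few and Rogers [7] for coverings. Here are rounded values; the last row is taken from [6, 1].

| $n$ | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|
| sphere bound | .07697 | .07503 | .07352 | .07230 | .07130 | .07045 |
| $\Gamma_n$ | .07787 | .07609 | .07465 | .07347 | .07248 | .07164 |
| known construction | .07854 | .07660 | .07563 | .07424 | .07273 | .07168 |

The planar proof works on Voronoi cells and uses Euler's formula to bound their average number of sides. No such bound exists for $n\ge3$. We start instead from an idea of Briani and Bucur [4], who maximized the mean-to-max ratio of the distance function in the plane. They leave the Voronoi cells aside and pass to the Delaunay triangulation. There they sum an inequality on single triangles, which involves the circumradius and is sharp on the equilateral one.

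That argument gives upper bounds for the mean distance. It does not directly give lower bounds, because the point of $X$ nearest to $y$ need not be a vertex of the simplex containing $y$. We therefore use the Delaunay simplices of *all* dimensions, each paired with its dual Voronoi face. The divergence theorem carries the energy from dimension $k$ to dimension $k+1$, and at each step we apply a one-simplex inequality which is sharp on the regular simplex. As in [4], we need a bound on the circumradii. There it comes from the inradius, while here we obtain it by truncation.

The weights in this transfer are the barycentric coordinates of the circumcentres. They may be negative, which rules out Jensen's inequality, and this is the main difficulty. Signed decompositions of this kind appear in [8, 12]. The quadratic function $g$ of Section 3 is the one studied by Rajan [14], and averaging over relabellings of the vertices is a device from [7].

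**Plan of the paper.** Section 2 contains the transfer inequality and the functions attached to the regular simplex. In Section 3 we prove our main result.

**Theorem 1.1.** *Let $3\le n\le8$. Then $G(X)\ge\Gamma_n$ for every periodic set $X\subset\mathbb R^n$.*

The conjecture was made for all $n$, and we do not prove it for $n\ge9$. Section 4 gives some consequences. The proof uses finitely many inequalities between explicit numbers, which are checked in the Appendix.

## 2. Preliminaries and the regular simplex

Throughout, $3\le n\le 8$ and
$$r_k=\frac k{k+1},\qquad m_k=\frac2{n-k},\qquad p_k=\frac{2(k+1)}{k(k-1)},\qquad \mu=\frac n2,\qquad \nu=\mu+2 .$$
We also fix
$$\varepsilon=\frac1{30},\qquad \delta=\frac1{(n+1)^2},\qquad \bar s=r_n+\delta,\qquad \theta=1-\frac{\nu\delta}{r_n}.$$
Notice that $\bar s<10/11$.

For a $k$-simplex $\sigma$ we denote by $|\sigma|$ its $k$-volume, by $o_\sigma$ its circumcentre and by $r(\sigma)$ its *squared* circumradius. We call $\beta_0,\dots,\beta_k$ the barycentric coordinates of $o_\sigma$, and $\sigma_i$ the facet opposite to the $i$-th vertex. Given a function $f$ of $(k-1)$-simplices, we put
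$$\widehat f(\sigma)=\sum_{i=0}^k\beta_i\,f(\sigma_i).$$

### The Delaunay triangulation

We call $X$ *generic* if two conditions hold: the points of $X$ on any empty sphere are affinely independent, and no Delaunay $n$-simplex has $r(\sigma)=\bar s$.

Every periodic set can be made generic by an arbitrarily small periodic perturbation. Indeed, pass to a sublattice of periods whose nonzero vectors are longer than three times the covering radius. The points on an empty sphere then lie in different orbits, and the orbits can be moved independently.

For generic $X$, each Delaunay $k$-simplex $\sigma$ has a dual Voronoi face
$$\sigma^*=\{y:\ |y-v|=d(y,X)\text{ for all vertices }v\text{ of }\sigma\}.$$
This is a convex polytope of dimension $n-k$, contained in the affine space through $o_\sigma$ orthogonal to $\sigma$. Its facets are the faces $\tau^*$, where $\tau$ runs over the Delaunay $(k+1)$-simplices containing $\sigma$. On $\sigma^*$ the function $s(y)=d(y,X)^2$ satisfies
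$$s(y)=r(\sigma)+|y-o_\sigma|^2. \tag{2.1}$$

Let $\Pi$ be a fundamental domain. For a function $f(\sigma,s)$ we define
$$I_k[f]=\frac1{\binom nk|\Pi|}\sum_\sigma|\sigma|\int_{\sigma^*}f(\sigma,s(y))\,d\mathcal H^{n-k}(y),$$
where the sum is over the Delaunay $k$-simplices modulo periods. We write $\bar I_k[f]=I_k[f\,\mathbf 1_{s\le\bar s}]$ and
$$L_kf=f+m_k\,(s-r(\sigma))\,\partial_sf .$$

**Lemma 2.1.** *Let $X$ be generic. Then*
$$I_1[1]=1,\qquad I_1[s]=\frac{n+2}n\langle d(\cdot,X)^2\rangle,\qquad I_1[s^{-\mu}]=\omega_n\rho(X). \tag{2.2}$$
*Moreover, let $1\le k\le n-1$. If $f$ is $C^1$ in $s>0$ and $f(\sigma,\bar s)\ge0$ for all $k$-simplices $\sigma$, then*
$$\bar I_k[L_kf]\ge \bar I_{k+1}[\widehat f\,]. \tag{2.3}$$

*Proof.* The facet $e^*$ dual to an edge $e$ lies in a hyperplane at distance $|e|/2$ from both ends of $e$. We get (2.2) by computing the fluxes of $y-v$, $|y-v|^2(y-v)$ and $|y-v|^{-n}(y-v)$ out of the Voronoi cell of $v$, and summing over $v$.

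For (2.3), apply the divergence theorem on the convex set $\sigma^*\cap\{s\le\bar s\}$ to the field $f(\sigma,s(y))(y-o_\sigma)$. By (2.1) its divergence is $(n-k)L_kf$. Its flux through the spherical part of the boundary is nonnegative.

Now let $\sigma=\tau_i$. The outer normal $N$ of $\sigma^*$ along $\tau^*$ is the inner normal of $\tau$ along $\sigma$. Hence, for $y\in\tau^*$,
$$|\sigma|\,(y-o_\sigma)\cdot N=|\sigma|\,(o_\tau-o_\sigma)\cdot N=(k+1)\,|\tau|\,\beta_i(\tau).$$
It remains to sum over $\sigma$ and to use $(n-k)\binom nk=(k+1)\binom n{k+1}$. ∎

### The regular simplex

Let $w_1,\dots,w_{n-1}$ be independent random variables in $[0,1]$ with $\mathbb P(w_k\le t)=t^{1/m_k}$. Put $W_0=1$, $Z_0=0$ and
$$W_k=W_{k-1}w_k,\qquad Z_k=Z_{k-1}+r_k(1-w_k)W_{k-1},\qquad S=r_nW_{n-1}+Z_{n-1}.$$

Let $T$ have edges of length $\sqrt2$. Its barycentric subdivision consists of congruent simplices $[o_0,\dots,o_n]$. In each of them the vectors $o_k-o_{k-1}$ are mutually orthogonal, $|o_k-o_0|^2=r_k$, and $o_0$ is the nearest vertex of $T$.

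A uniform point of $[o_k,\dots,o_n]$ has the form $o_k+\sqrt{w_k}\,(y-o_k)$, with $y$ uniform in $[o_{k+1},\dots,o_n]$. Its squared distance from $o_0$ is $r_k+w_k(|y-o_0|^2-r_k)$. So $S$ is the squared distance from $o_0$ to a uniform point of $[o_1,\dots,o_n]$. Integration along rays from $o_0$ gives
$$\mathbb E S=\frac{n+2}n\langle d(\cdot,\mathrm{vert}\,T)^2\rangle_T,\qquad \mathbb E S^{-\mu}=\omega_n\rho_T. \tag{2.4}$$

We introduce the convex function
$$F(t)=t-\mathbb ES+\lambda\,(t^{-\mu}-\mathbb ES^{-\mu}),\qquad \lambda=\frac{\mathbb ES}{\mu\,\mathbb ES^{-\mu}}.$$
In view of (2.2) and (2.4), our goal is to prove $I_1[F]\ge0$.

For $s>0$ and $0\le k\le n-1$, define
$$a_k(s)=\mathbb E\,F(sW_k+Z_k),\qquad b_k(s)=\mathbb E\,[Z_k\,F'(sW_k+Z_k)].$$
Thus $a_0=F$ and $b_0=0$. Since $\mathbb EF(S)=\mathbb E[SF'(S)]=0$, we have
$$a_{n-1}(r_n)=0,\qquad r_na_{n-1}'(r_n)+b_{n-1}(r_n)=0. \tag{2.5}$$

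For a smooth function $H$, let $M_k(s,\ell)=\mathbb EH(sW_k+\ell Z_k)$. Then $M_k(s,\ell)=\mathbb EM_{k-1}(\ell r_k+w_k(s-\ell r_k),\ell)$, and an integration by parts in $w_k$ gives
$$M_k+m_k(s-\ell r_k)\,\partial_sM_k=M_{k-1}. \tag{2.6}$$
Take $H=F$. Evaluating this identity and its $\ell$-derivative at $\ell=1$, we find
$$a_k+m_k(s-r_k)a_k'=a_{k-1},\qquad b_k+m_k(s-r_k)b_k'=b_{k-1}+m_kr_ka_k'. \tag{2.7}$$

Finally, we set
$$B_k=m_kb_k'\quad(k\ge1),\qquad C_k=m_ka_k'-p_kb_{k-1}\quad(k\ge2).$$
The next lemma will reduce all our estimates to the single point $s=r_n$.

**Lemma 2.2.** *The following hold on $(0,\infty)$.*

*(i) For $1\le k\le n-1$, the function $a_k$ is convex, $b_k'$ is positive and nonincreasing, and $s^\nu b_k'(s)$ is nondecreasing. In particular $b_k'(s)\ge\theta\,b_k'(r_n)$ for $s\le\bar s$.*

*(ii) For $2\le k\le n-1$, the function $C_k$ is convex and nonincreasing.*

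*Proof.* Let $Y_k=Z_k/W_k$, and let $f_k$ be the density of the measure $\mathbb E[W_k^{-\mu};\,Y_k\in dt]$. With $K=\lambda\mu(\mu+1)$ we have
$$a_k''(s)=K\int_0^\infty\frac{f_k(t)\,dt}{(s+t)^\nu},\qquad b_k'(s)=K\int_0^\infty\frac{t\,f_k(t)\,dt}{(s+t)^\nu}.$$
This proves (i), since $(r_n/\bar s)^\nu\ge\theta$. It also shows that (ii) follows from
$$m_kf_k(t)\le p_k\,t\,f_{k-1}(t). \tag{2.8}$$

We have $Y_k+r_k=(Y_{k-1}+r_k)/w_k$. The density of $w_k$, multiplied by $w^{-\mu}$, equals $w^{-k/2-1}/m_k$. Hence $m_kf_k(t)=(t+r_k)^{k/2-1}h_k(t)$, where $h_1$ is constant and
$$h_k(t)=\int_0^tf_{k-1}(u)\,(u+r_k)^{-k/2}\,du\qquad(k\ge2).$$

Put $q_k=t/(t+r_k)$. We claim that $h_k/q_k^{(k-1)/2}$ is nondecreasing. This is clear for $k=1$. For $k\ge2$ the numerator and the denominator vanish at $0$, and the ratio of their derivatives is a positive multiple of
$$\frac{h_{k-1}}{q_{k-1}^{(k-2)/2}}\;q_{k-1}^{1/2}\,(t+r_k)^{1/2}.$$
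By induction this ratio is nondecreasing, and the claim follows.

Taking logarithmic derivatives in the claim gives $h_k\le p_k\,t\,(t+r_k)\,h_k'$, which is (2.8). ∎

## 3. Proof of Theorem 1.1: inequalities on Delaunay simplices

Let $\sigma$ be a $k$-simplex with vertices $v_0,\dots,v_k$, where $k\ge1$. For $y=\sum t_iv_i\in\sigma$, written in barycentric coordinates, put
$$g(y)=r(\sigma)-|y-o_\sigma|^2=\sum_{i<j}t_it_j|v_i-v_j|^2 .$$
The restriction of $g$ to a face is the corresponding function of that face. We define
$$\ell=\frac1{k(k+1)}\sum_{i<j}|v_i-v_j|^2,\qquad z=1-\ell,$$
and we call $D$ the squared distance between $o_\sigma$ and the centroid. Integrating $g$, and evaluating it at the centroid, we get
$$\langle g\rangle_\sigma=\frac{k\ell}{k+2},\qquad r(\sigma)=r_k\ell+D. \tag{3.1}$$

On the regular $k$-simplex with edges $\sqrt2$, the mean of $g^2$ is
$$\gamma_k=\frac{k(k^2+5k+2)}{(k+2)(k+3)(k+4)}.$$
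We measure the deviation of $\sigma$ from that simplex by
$$V=P-2\ell+1,\qquad\text{where } P=\langle g^2\rangle_\sigma/\gamma_k .$$
The quantity $P$ is a convex function of the squared edge lengths, and it is invariant under relabelling the vertices. Averaging over the relabellings gives $P\ge\ell^2$, that is, $V\ge z^2$. For an edge we have $V=z^2$ and $D=0$.

We set $\alpha_2=5$ and $\eta_2=1/2$. For $k\ge3$ we set
$$\alpha_k=\frac{4(k+1)(k+3)}{(k-1)(k^2+3k-2)},\qquad \eta_k=\alpha_k-2p_k .$$
The following lemma makes no assumption on the signs of the $\beta_i$.

**Lemma 3.1.** *Let $\sigma$ be a $k$-simplex with $k\ge2$. If $k=2$, assume that $r(\sigma)\le10/11$. Then*
$$\widehat z=z+p_kD,\qquad \widehat V\ge V+D\,(\alpha_kz-\eta_k).$$

*Proof.* The divergence theorem on $\sigma$, applied to the field $g^j\,(y-o_\sigma)$, gives
$$\sum_i\beta_i\langle g^j\rangle_{\sigma_i}=\Big(1+\frac{2j}k\Big)\langle g^j\rangle_\sigma-\frac{2j}k\,r(\sigma)\,\langle g^{j-1}\rangle_\sigma .$$
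For $j=1$, together with (3.1), this gives $\widehat\ell=\ell-p_kD$.

For $j=2$ it gives $\widehat P=hP-\alpha\,r(\sigma)\,\ell$, where $\alpha=4/((k+2)\gamma_{k-1})$ and $h$ depends only on $k$. The regular simplex shows that $h=1+\alpha r_k$. Therefore
$$\widehat V-V=\alpha r_k(P-\ell^2)+D\,(\alpha z-\alpha+2p_k). \tag{3.2}$$
If $k\ge3$, then $\alpha=\alpha_k$ and the lemma follows from $P\ge\ell^2$.

Let $k=2$, so that $\alpha=15/2$. Let $e_1=3\ell$, $e_2$ and $e_3$ be the elementary symmetric functions of the three numbers $|v_i-v_j|^2/2$. Write $e_2=3\ell^2(1-u)$, with $u\ge0$. Direct integration gives $P=(e_1^2-e_2)/6$, so that $P-\ell^2=u\ell^2/2$.

By Heron's formula $u<1/4$. Using also Newton's inequality $3e_1e_3\le e_2^2$, we get
$$r(\sigma)=\frac{2e_3}{3\ell^2(1-4u)}\le\frac{2\ell}3\cdot\frac{(1-u)^2}{1-4u}.$$
Thus $D(1-4u)\le\frac23\ell(2u+u^2)\le\frac32\ell u$, and consequently
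$$P-\ell^2\ge\frac{D\ell^2}{3\ell+8D}\ge\frac{D(7\ell-8D)}{25}.$$
The last step amounts to $(\ell-4D)^2\ge0$. Now (3.2) gives
$$\widehat V-V\ge D\Big(5z-\frac12\Big)+\frac D{10}\,(4+11z-16D).$$
By (3.1), the assumption $r(\sigma)\le10/11$ reads $4+11z\ge\frac{33}2D$. So the last term is nonnegative. ∎

We next state the numerical facts that we need. They are proved in the Appendix.

**Lemma 3.2.** *With all functions evaluated at $s=r_n$, the following hold.*

*(a) We have $a_k'>0$ for $1\le k\le n-1$. Moreover $\theta B_1\ge2\varepsilon$, and $\theta B_k\ge\varepsilon\alpha_k$ for $2\le k\le n-1$.*

*(b) For $2\le k\le n-1$, the number $c_k=C_k+\delta C_k'-\varepsilon\eta_k$ is positive, and*
$$B_k\le Q_k:=\Big(\sqrt{\frac{c_kr_k}{\bar s-r_k}}+\sqrt{\varepsilon\alpha_k}\Big)^2,\qquad \nu(r_n-r_k)B_k\le r_kr_n|C_k'| .$$

*(c) Put $A_{n-1}=\delta a_{n-1}'$, and $A_k=m_{k+1}(\bar s-r_{k+1})\,a_{k+1}'$ for $k\le n-2$. Then, for $1\le k\le n-1$,*
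$$J_k:=\frac{\max\{(b_k+\theta\delta b_k')^2,\ (b_k+\delta b_k')^2\}}{4\varepsilon A_k}\le1 .$$

*(d) $-(b_{n-1}+\delta b_{n-1}')(p_n+1/r_n)\ge\varepsilon(\eta_n+\alpha_n^2\delta/4)$.*

To a $k$-simplex $\sigma$, with $1\le k\le n-1$, we attach the energy
$$\mathcal E_k(\sigma,s)=a_k(s)-b_k(s)\,z(\sigma)+\varepsilon V(\sigma).$$
The following proposition collects the one-simplex inequalities. Those in (i), (ii) and (iii) are equalities on regular simplices with edges $\sqrt2$.

**Proposition 3.3.** *Let $\sigma$ be a $k$-simplex.*

*(i) If $k=1$ and $r(\sigma)\le s\le\bar s$, then $F\ge L_1\mathcal E_1$.*

*(ii) If $2\le k\le n-1$ and $r(\sigma)\le s\le\bar s$, then $\widehat{\mathcal E}_{k-1}\ge L_k\mathcal E_k$.*

*(iii) If $k=n$ and $s=r(\sigma)\le\bar s$, then $\widehat{\mathcal E}_{n-1}\ge0$.*

*(iv) If $1\le k\le n-1$, then $\mathcal E_k(\sigma,\bar s)\ge0$. Moreover $F\ge0$ on $[\bar s,\infty)$.*

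*Proof.* Put $x=r(\sigma)-r_k=D-r_kz$. For $k\le n-1$, the identities (2.7) give
$$L_k\mathcal E_k=a_{k-1}-b_{k-1}z-m_ka_k'D+B_k\,xz+\varepsilon V. \tag{3.3}$$

**Step 1: edges.** Here $D=0$, $x=-z/2$ and $V=z^2$. Hence
$$F-L_1\mathcal E_1=\big(B_1(s)/2-\varepsilon\big)z^2 .$$
This is nonnegative by Lemma 2.2(i) and Lemma 3.2(a).

**Step 2: intermediate dimensions.** Put $e=\varepsilon\alpha_k$ and
$$c(s)=C_k(r_n)+C_k'(r_n)(s-r_n)-\varepsilon\eta_k .$$
By Lemma 2.2(ii) and Lemma 3.2(b), we have $C_k(s)-\varepsilon\eta_k\ge c(s)\ge c_k>0$ for $s\le\bar s$. So Lemma 3.1 and (3.3) give
$$\widehat{\mathcal E}_{k-1}-L_k\mathcal E_k\ge R:=D\,(c(s)+ez)-B_k(s)\,xz .$$

If $z\le0$, then
$$R=c(s)D+(B_k(s)-e)D|z|+r_kB_k(s)z^2 .$$
This is nonnegative, because $B_k(s)\ge\theta B_k(r_n)\ge e$. If $z>0$ and $x\le0$, then clearly $R\ge0$.

Suppose finally that $z>0$ and $x>0$. The inequality between the arithmetic and geometric means gives
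$$D\,(c(s)+ez)=(x+r_kz)(c(s)+ez)\ge xz\Big(\sqrt{c(s)r_k/x}+\sqrt e\Big)^2 .$$
Since $x\le s-r_k$, it suffices to prove
$$\Big(\sqrt{c(s)r_k}+\sqrt{e(s-r_k)}\Big)^2\ge(s-r_k)B_k(s)\qquad\text{for }r_k\le s\le\bar s. \tag{3.4}$$

For $s\ge r_n$, this follows from $c(s)\ge c_k$ and $B_k(s)\le B_k(r_n)\le Q_k$.

On $[r_k,r_n]$ the left-hand side of (3.4) is concave. By Lemma 2.2(i), the right-hand side is at most
$$\psi(s)=B_k(r_n)(s-r_k)(r_n/s)^\nu .$$
The function $\psi$ is concave on this interval, because there $(\nu+1)(s-r_k)\le7s/4<2s$. So it is enough to compare the left-hand side with the tangent line to $\psi$ at $r_n$, and only at the two endpoints.

At $r_n$ this has just been done. At $r_k$ the tangent line has the value $\nu B_k(r_n)(r_n-r_k)^2/r_n$. The left-hand side equals $r_kc(r_k)$, which is at least $r_k|C_k'(r_n)|(r_n-r_k)$. The last inequality of Lemma 3.2(b) now proves (3.4).

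**Step 3: full-dimensional simplices.** Write $a=a_{n-1}$ and $b=b_{n-1}$. Now $x=s-r_n\le\delta$ and $z=(D-x)/r_n$. From Lemma 3.1 and $V\ge z^2$ we obtain
$$\widehat{\mathcal E}_{n-1}\ge\Big[a(s)+\frac{x\,b(s)}{r_n}\Big]-b(s)\Big(p_n+\frac1{r_n}\Big)D+\varepsilon\,(z^2+\alpha_nDz-\eta_nD).$$

Since $a$ is convex and $b$ is increasing, the bracket is at least $a(r_n)+xa'(r_n)+xb(r_n)/r_n$. By (2.5) this equals zero.

If $z\ge0$, then $z^2+\alpha_nDz\ge0$. If $z<0$, then $D<\delta$, and so
$$z^2+\alpha_nDz\ge-\alpha_n^2D^2/4\ge-\alpha_n^2\delta D/4 .$$
Finally $b(s)\le b(r_n)+\delta b'(r_n)$, because $b$ is increasing and concave. Thus (iii) follows from Lemma 3.2(d).

**Step 4: the truncation level.** By convexity and Lemma 3.2(a), we have $a_k'(s)\ge a_k'(r_n)>0$ for $s\ge r_n$. By (2.5), $a_{n-1}(\bar s)\ge A_{n-1}$. A downward induction using (2.7) then gives $a_k(\bar s)\ge A_k>0$ for all $k\ge1$.

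By Lemma 2.2(i), the number $b_k(\bar s)-b_k(r_n)$ lies between $\theta\delta b_k'(r_n)$ and $\delta b_k'(r_n)$. Therefore $V\ge z^2$ and Lemma 3.2(c) give
$$\mathcal E_k(\sigma,\bar s)\ge a_k(\bar s)-\frac{b_k(\bar s)^2}{4\varepsilon}\ge0 .$$
For $s\ge\bar s$ we have $F(s)=a_1(s)+m_1(s-r_1)a_1'(s)>0$. ∎

**Proof of Theorem 1.1.** The functional $G$ is invariant under dilations and continuous under periodic perturbations. So we may assume that $\rho(X)=\rho_T$ and that $X$ is generic.

By Proposition 3.3(iv), inequality (2.3) applies to each $\mathcal E_k$. We use Proposition 3.3 and (2.3) alternately:
$$I_1[F]\ge\bar I_1[F]\ge\bar I_1[L_1\mathcal E_1]\ge\bar I_2[\widehat{\mathcal E}_1]\ge\bar I_2[L_2\mathcal E_2]\ge\dots\ge\bar I_n[\widehat{\mathcal E}_{n-1}]\ge0 .$$
On the other hand, (2.2) and (2.4) give
$$I_1[F]=\frac{n+2}n\Big(\langle d(\cdot,X)^2\rangle-\langle d(\cdot,\mathrm{vert}\,T)^2\rangle_T\Big).$$
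Hence $G(X)\ge\Gamma_n$. ∎

## 4. Further remarks and applications

The theorem gives a bound for finite sets which has no error term.

**Corollary 4.1.** *Let $3\le n\le8$. Every set $Y\subset\mathbb R^n$ of $N$ points satisfies*
$$\int_{[0,1]^n}d(y,Y)^2\,dy\ge n\,\Gamma_n\,N^{-2/n}.$$

*Proof.* The set $X=Y+\mathbb Z^n$ has density at most $N$, and $d(\cdot,X)\le d(\cdot,Y)$. ∎

The body-centred cubic lattice $A_3^*$ and the lattices $D_4$ and $E_8$ have normalized second moments $19/(192\sqrt[3]2)$, $13/(120\sqrt2)$ and $929/12960$, see [6]. Comparing these with the values of $\Gamma_n$ in the Appendix, we get the following.

**Corollary 4.2.** *We have*
$$G(A_3^*)<1.0086\,G_3,\qquad G(D_4)<1.0069\,G_4,\qquad G(E_8)<1.0007\,G_8 .$$

The sphere bound gives factors of about $1.020$, $1.021$ and $1.017$.

**Remark 4.3.** Lemmas 2.1, 2.2 and 3.1 hold in every dimension. The restriction $n\le8$ enters through the numerical conditions used in Proposition 3.3. For $n=8$ the number $c_2$ is already close to zero, so going further will probably require different energies.

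## Appendix. Proof of Lemma 3.2

Write $r=r_n$ and $S_k=rW_k+Z_k$, and define
$$v_{k,j}=\binom{\mu+j-1}{j}\,\mathbb E\Big[\Big(\frac{rW_k}{S_k}\Big)^j\Big(\frac r{S_k}\Big)^\mu\Big].$$
This is $(-1)^jr^{\mu+j}/j!$ times the $j$-th derivative of $s\mapsto\mathbb E(sW_k+Z_k)^{-\mu}$ at $s=r$. Differentiating (2.6) with $H(t)=t^{-\mu}$ and $\ell=1$, we obtain
$$v_{0,j}=\binom{\mu+j-1}j,\qquad v_{k,j}=\frac{n-k}{n-k+2j}\Big(v_{k-1,j}+\frac{2(j+1)}{n(k+1)}\,v_{k,j+1}\Big). \tag{A.1}$$

Since $S_k\ge\max\{1/2,\,rW_k\}$, we have $0\le v_{k,j}\le16\,v_{0,j}$. The coefficients in (A.1) are positive, and the coefficient of $v_{k,j+1}$ is less than $1/2$. Hence, running (A.1) downwards from a large index $j$ with these two starting values gives rational lower and upper bounds which converge geometrically.

We also have
$$\mathbb EW_k=\frac{(n-k)(n-k+1)}{n(n+1)},\qquad \mathbb EZ_k=\sum_{i=1}^k\frac{2(n-i+1)\,r_i}{n(n+1)} .$$
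With $\kappa=\mathbb ES/(\mu\,v_{n-1,0})$, the values at $s=r$ are
$$a_k'=\mathbb EW_k-\frac{\kappa\,v_{k,1}}r,\qquad a_k''=\frac{2\kappa\,v_{k,2}}{r^2},$$
$$b_k=\mathbb EZ_k-\kappa(\mu v_{k,0}-v_{k,1}),\qquad b_k'=\frac\kappa r\big((\mu+1)v_{k,1}-2v_{k,2}\big).$$
Moreover, by (2.4),
$$\Gamma_n=\frac{\mathbb ES}{(n+2)\,r}\Big(\frac{v_{n-1,0}}{\omega_n}\Big)^{2/n}.$$

| $n$ | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|
| $v_{n-1,0}$ | 1.43228 | 1.65841 | 1.88524 | 2.11206 | 2.33866 | 2.56499 |
| $\Gamma_n$ | .077875 | .076087 | .074654 | .073475 | .072484 | .071636 |

In the next table, $a_k'$, $a_k''$, $b_k$ and $b_k'$ are given in units of $10^{-5}$, with an error of less than two units. This accuracy suffices for all the inequalities of Lemma 3.2. The last four columns are rounded values of the derived quantities; recall that $C_k'=m_ka_k''-p_kb_{k-1}'$.

| $n$ | $k$ | $a_k'$ | $a_k''$ | $b_k$ | $b_k'$ | $c_k$ | $B_k$ | $Q_k$ | $J_k$ |
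|---|---|--:|--:|--:|--:|--:|--:|--:|--:|
| 3 | 1 | 11253 | | −2167 | 31174 | | .312 | | .06 |
| 3 | 2 | 2688 | 19140 | −2016 | 20593 | .0676 | .412 | .929 | .54 |
| 4 | 1 | 17702 | | −1069 | 34849 | | .232 | | .01 |
| 4 | 2 | 5906 | 44177 | −2057 | 36940 | .0503 | .369 | .719 | .19 |
| 4 | 3 | 1661 | 9228 | −1329 | 17634 | .0372 | .353 | .762 | .66 |
| 5 | 1 | 23483 | | −172 | 36256 | | .181 | | .04 |
| 5 | 2 | 9385 | 70562 | −1373 | 48350 | .0339 | .322 | .561 | .01 |
| 5 | 3 | 3637 | 25332 | −1658 | 36160 | .0327 | .362 | .618 | .36 |
| 5 | 4 | 1097 | 5194 | −914 | 15165 | .0260 | .303 | .686 | .76 |
| 6 | 1 | 28590 | | 501 | 36522 | | .146 | | .09 |
| 6 | 2 | 12936 | 96457 | −526 | 56056 | .0205 | .280 | .439 | .06 |
| 6 | 3 | 5808 | 45567 | −1336 | 51994 | .0256 | .347 | .496 | .06 |
| 6 | 4 | 2451 | 15879 | −1303 | 33730 | .0258 | .337 | .578 | .54 |
| 6 | 5 | 766 | 3226 | −656 | 13220 | .0182 | .264 | .626 | .84 |
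| 7 | 1 | 33097 | | 994 | 36181 | | .121 | | .12 |
| 7 | 2 | 16432 | 121114 | 279 | 61155 | .0099 | .245 | .336 | .20 |
| 7 | 3 | 8122 | 67980 | −718 | 64683 | .0183 | .323 | .396 | .03 |
| 7 | 4 | 3945 | 30944 | −1194 | 51601 | .0228 | .344 | .481 | .16 |
| 7 | 5 | 1751 | 10617 | −1028 | 31044 | .0194 | .310 | .542 | .70 |
| 7 | 6 | 558 | 2146 | −488 | 11682 | .0132 | .234 | .578 | .90 |
| 8 | 1 | 37088 | | 1352 | 35513 | | .101 | | .16 |
| 8 | 2 | 19802 | 144256 | 980 | 64431 | .0016 | .215 | .225 | .37 |
| 8 | 3 | 10521 | 91310 | −6 | 74566 | .0118 | .298 | .312 | .22 |
| 8 | 4 | 5558 | 49131 | −780 | 67427 | .0189 | .337 | .399 | .00 |
| 8 | 5 | 2848 | 21920 | −1035 | 49610 | .0184 | .331 | .462 | .29 |
| 8 | 6 | 1306 | 7454 | −821 | 28513 | .0148 | .285 | .512 | .84 |
| 8 | 7 | 421 | 1502 | −374 | 10447 | .0098 | .209 | .540 | .95 |

(a) All the $a_k'$ are positive. We have $\theta B_1>0.09>2\varepsilon$, and $\theta B_k>0.19>1/6\ge\varepsilon\alpha_k$ for $k\ge2$.

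(b) The table shows that $c_k>0$ and $B_k<Q_k$. The quotient $\nu(r_n-r_k)B_k/(r_kr_n|C_k'|)$ is largest for $(n,k)=(8,2)$, where it is less than $0.83$.

(c) This is the last column.

(d) The two sides have the following rounded values.

| $n$ | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|
| left | .0194 | .0130 | .0089 | .0063 | .0047 | .0036 |
| right | .0158 | .0053 | .0025 | .0014 | .0008 | .0005 |

This proves the lemma. ∎

## References

1. E. Agrell, T. Eriksson, *Optimization of lattices for quantization*, IEEE Trans. Inform. Theory 44 (1998).
2. A. D. Aydin, M. Iacobelli, *Local crystallization in three-dimensional quantization*, arXiv:2610.28547.
3. E. S. Barnes, N. J. A. Sloane, *The optimal lattice quantizer in three dimensions*, SIAM J. Algebraic Discrete Methods 4 (1983).
4. L. Briani, D. Bucur, *Mean-to-max ratio of the torsion function and honeycomb structures*, arXiv preprint (2023).
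5. J. H. Conway, N. J. A. Sloane, *A lower bound on the average error of vector quantizers*, IEEE Trans. Inform. Theory 31 (1985).
6. J. H. Conway, N. J. A. Sloane, *Sphere Packings, Lattices and Groups*, 3rd ed., Springer, 1999.
7. H. S. M. Coxeter, L. Few, C. A. Rogers, *Covering space with equal spheres*, Mathematika 6 (1959).
8. H. Edelsbrunner, A. Glazyrin, O. R. Musin, A. Nikitenko, *The Voronoi functional is maximized by the Delaunay triangulation in the plane*, Combinatorica 37 (2017).
9. L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum*, Springer, 1953.
10. A. Gersho, *Asymptotically optimal block quantization*, IEEE Trans. Inform. Theory 25 (1979).
11. S. Graf, H. Luschgy, *Foundations of Quantization for Probability Distributions*, Lecture Notes in Math. 1730, Springer, 2000.
12. A. N. Hirani, K. Kalyanaraman, E. B. VanderZee, *Delaunay Hodge star*, Comput.-Aided Des. 45 (2013).
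13. T. Liu, *Optimality of the $D_4$ lattice quantizer*, arXiv:2611.00100.
14. V. T. Rajan, *Optimality of the Delaunay triangulation in $\mathbb R^d$*, Discrete Comput. Geom. 12 (1994).
15. C. A. Rogers, *The packing of equal spheres*, Proc. London Math. Soc. 8 (1958).
16. P. L. Zador, *Asymptotic quantization error of continuous signals and the quantization dimension*, IEEE Trans. Inform. Theory 28 (1982).
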